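\documentclass[11pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{remark}{Remark}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}

\begin{document}

\title[Non-contractible Reeb orbits in dimension three]{The growth of the number of non-contractible Reeb orbits on closed three-manifolds and closed geodesics on Finsler $\mathbb{R}P^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a dichotomy for an arbitrary Reeb flow on a closed connected three-manifold $Y$. Either the number of non-contractible simple periodic orbits of period $\le T$ grows at least like $T^2$, or $Y$ is a connected sum of lens spaces and copies of $\Sp^1\times\Sp^2$ and there are exactly two such orbits for each lens space. Every such connected sum carries a flow of the second kind. In particular, a non-contractible periodic orbit exists whenever $\pi_1(Y)$ is not free. We obtain similar dichotomies for symmetric orbits and for orbits in a given residue class. As an application, a Finsler metric on $\R P^2$ has either exactly two or at least quadratically many non-contractible closed geodesics, with no curvature or non-degeneracy assumption. The proofs rely on the recently announced existence of Birkhoff sections.
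\end{abstract}

\maketitle

\section{Introduction}

Since Poincar\'e and Birkhoff, periodic motions with two degrees of freedom have been found by passing to the return map of a surface of section. When the section is an annulus, a theorem of Franks \cite{Franks92} shows that one periodic point forces infinitely many. Hofer, Wysocki and Zehnder \cite{HWZ} obtained in this way the first ``two or infinity'' theorem for Reeb flows. Today the total number of periodic Reeb orbits in dimension three is well understood. There is always one \cite{Taubes}, there are at least two \cite{CGH}, and there are two or infinitely many \cite{CDR, CGHL2, TI}. Albach \cite{Albach} proved quadratic growth for reversible Finsler two-spheres; see \cite{AHO} for the corresponding conjecture on Reeb flows.

These results do not say in which homotopy classes the orbits lie. This is a separate question, because a flow can have infinitely many periodic orbits, all contractible, on a manifold with infinite fundamental group.

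The closest earlier work on this question is due to Liu, Wang and Yan. They refined Franks' theorem to periods prime to a given number \cite{LWY1}, and they proved that such orbits grow quadratically \cite{LWY2}, extending an estimate of Neumann \cite{Neumann}. They deduced a dichotomy for symmetric orbits on dynamically convex three-spheres, and one for non-contractible closed geodesics on pinched Finsler projective planes. The convexity and pinching assumptions provide an annulus compatible with the covering. In another direction, Hryniewicz, Momin and Salom\~ao \cite{HMS} found orbits in prescribed classes in the complement of a non-resonant Hopf link.

In this article we treat all contact forms on all closed three-manifolds. We replace the annulus by a Birkhoff section of arbitrary topology (see Section \ref{sub: sections} for the definition).

\begin{theorem*}[\cite{BS}]
Every Reeb flow on a closed three-manifold has a Birkhoff section.
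\end{theorem*}

This theorem is a recent preprint. We use it as a black box, and only in Lemma \ref{lem: section}. Independently of it, our proofs apply to the flows known to have a Birkhoff section, which include those of generic contact forms \cite{CDHR, CM}.

\subsection{The growth of the number of non-contractible Reeb orbits}

Throughout, $Y$ is a closed connected three-manifold, $\lambda$ is a smooth contact form on $Y$, and $R$ is its Reeb vector field. A \emph{simple orbit} is an embedded periodic orbit of $R$, traversed once. We say that a set $\mathcal S$ of simple orbits \emph{grows at least quadratically} if
\[\liminf_{T\to+\infty}\frac{1}{T^2}\,\sharp\{\gamma\in\mathcal S:\ \gamma \text{ has period}\le T\}>0,\]
where the value $+\infty$ is allowed. We do not count $\Sp^3$ and $\Sp^1\times\Sp^2$ as lens spaces, and the empty connected sum is $\Sp^3$.

\begin{theorem}\label{thm: main}
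For every contact form $\lambda$ on $Y$, one of the following holds.
\begin{itemize}
\item[i)] The set of non-contractible simple orbits grows at least quadratically.
\item[ii)] $Y$ is a connected sum of $\ell\ge0$ lens spaces and $m\ge 0$ copies of $\Sp^1\times\Sp^2$, and there are exactly $2\ell$ non-contractible simple orbits.
\end{itemize}
Conversely, every such connected sum carries a contact form with exactly $2\ell$ non-contractible simple orbits.
\end{theorem}

The manifolds with $\ell=0$ are those with free fundamental group. So Theorem \ref{thm: main} determines when the orbit given by the Weinstein conjecture can be chosen non-contractible.

\begin{corollary}
Every Reeb flow on $Y$ has a non-contractible periodic orbit if and only if $\pi_1(Y)$ is not free.
\end{corollary}

\begin{remark}
Our growth constants depend on $\lambda$. The exponent $2$ is optimal for area preserving annulus homeomorphisms \cite{Neumann}. We do not discuss its optimality for Reeb flows.
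\end{remark}

\subsection{Symmetric orbits and non-contractible closed geodesics on Finsler \texorpdfstring{$\R P^2$}{RP2}}

The next theorem extends \cite[Theorem 11]{LWY1}, which concerns dynamically convex three-spheres, to all closed contact three-manifolds. We write $b_1$ for the first Betti number.

\begin{theorem}\label{thm: symmetric}
Let $\sigma$ be a diffeomorphism of $Y$ that preserves $\lambda$ and generates a free action of $\Z/k\Z$, $k\ge2$. Then the set of $\sigma$-invariant simple orbits either has at most $2b_1(Y)+2$ elements, or grows at least quadratically. If $b_1(Y)=0$, then in the first case it has exactly two elements.
\end{theorem}

The bound is attained for every value of $b_1$ (Remark \ref{rem: sharp}). We can also prescribe a single residue class, as in Dirichlet's theorem on primes. Recall that $\lambda$ is called \emph{Besse} if all of its Reeb orbits are periodic.

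\begin{theorem}\label{thm: residue}
Suppose that $\lambda$ is not Besse. Let $\chi:\pi_1(Y)\to\Z/k\Z$ be a surjective homomorphism, $\widehat Y$ the associated cover, and $c\ne0$ an element of $\Z/k\Z$. Then the set of simple orbits $\gamma$ with $\chi(\gamma)=c$ either has at most $2b_1(\widehat Y)+2$ elements, or grows at least quadratically.
\end{theorem}

Finally, we remove the curvature assumption from the dichotomy of \cite{LWY2} for Finsler projective planes.

\begin{theorem}\label{thm: finsler}
Let $F$ be any Finsler metric on $\R P^2$. Then either $F$ has exactly two non-contractible prime closed geodesics, or the number of those of length $\le l$ grows at least like $l^2$.
\end{theorem}

\subsection{Organization of the paper}
Section 2 collects the tools. In Section 3 we cut $Y$ into blocks adapted to the flow and prove Theorem \ref{thm: main}. In Section 4 we lift the blocks to cyclic covers and prove Theorems \ref{thm: symmetric}, \ref{thm: residue} and \ref{thm: finsler}.

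\section{Preliminaries}

\subsection{Primitive lattice points in a residue class}

A vector of $\Z^2$ is \emph{primitive} if its coordinates are coprime.

\begin{lemma}\label{lem: count}
Let $w_0\in\Z^2$ be primitive, $N\ge1$ an integer, and $\Omega\subset\R^2$ a non-empty bounded open convex set. As $t\to+\infty$, the number of primitive vectors $w\in t\Omega$ with $w\equiv w_0 \pmod N$ is asymptotic to $Ct^2$ for some $C>0$.
\end{lemma}

\begin{proof}
If $w\equiv w_0\pmod N$, every common divisor $d$ of the coordinates of $w$ is prime to $N$. For such a $d$, the conditions $w\in d\Z^2$ and $w\equiv w_0\pmod N$ define one coset of $dN\Z^2$. This coset has $t^2|\Omega|/(dN)^2+O(t/d+1)$ non-zero points in $t\Omega$, and only $d=O(t)$ can occur. By M\"obius inversion the number in question is
\[\frac{t^2|\Omega|}{N^2}\prod_{p\nmid N}\Big(1-\frac1{p^2}\Big)+O(t\log t).\qedhere\]
\end{proof}

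\subsection{Two results on surface homeomorphisms}

The first is the topological form of the Poincar\'e--Birkhoff theorem.

\begin{theorem}[\cite{Birkhoff, Guillou}]\label{thm: PB}
Let $\varphi$ be a homeomorphism of the closed annulus that is isotopic to the identity. Suppose that every essential simple closed curve in the interior meets its image. If a lift of $\varphi$ to the universal cover has negative translation number on one boundary line and positive translation number on the other, then this lift has an interior fixed point.
\end{theorem}

A homeomorphism of a closed oriented surface $S$ is \emph{Hamiltonian} if it is the endpoint of an isotopy $I$ from the identity and preserves a finite measure $\mu$ of full support with zero rotation vector. The last condition means that $\int_S\big(\int_{I(x)}\alpha\big)\,d\mu(x)=0$ for every closed one-form $\alpha$, where $I(x)$ is the path of $x$ under $I$. The following theorem of Le Calvez extends a result of Franks and Handel \cite{FH}.

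\begin{theorem}[\cite{LC06}]\label{thm: LC}
Let $\varphi\ne\mathrm{Id}$ be a Hamiltonian homeomorphism of a closed connected oriented surface. If the surface is a sphere, suppose that $\varphi$ has at least three fixed points. Then $\varphi$ has periodic points of arbitrarily large prime-period.
\end{theorem}

\subsection{Birkhoff sections and blow-up}\label{sub: sections}

A \emph{Birkhoff section} is an immersion $\iota:S\to Y$ of a compact surface with the following properties: $\iota(\partial S)$ is a finite union $B$ of simple orbits; $\iota$ embeds the interior of $S$ in $Y\setminus B$ transversely to $R$; and for some $T_0>0$, every orbit segment of length $T_0$ meets $\iota(S)$. We fix such a section.

Let $P$ be a finite set of simple orbits. We denote by $Y_P$ the compact manifold obtained from $Y$ by replacing each $\gamma\in P$ with its torus $\partial_\gamma$ of normal directions. The Reeb flow $\phi^t$ extends to a smooth flow on $Y_P$, given on $\partial_\gamma$ by the linearized flow (see \cite{Fried}). The form $\lambda$ pulls back to a smooth form on $Y_P$. We recover $Y$ by gluing to each $\partial_\gamma$ a solid torus $V_\gamma$ with core $\gamma$.

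The next lemma is proved by the averaging argument of Schwartzman \cite{Schwartzman} and Fried \cite{Fried}.

\begin{lemma}\label{lem: section}
There is a fibration $\theta:Y_B\to\R/\Z$ with connected fibres and $d\theta(R)>0$ everywhere.
\end{lemma}

\begin{proof}
Intersection with the section defines a class in $H^1(Y\setminus B;\Z)=H^1(Y_B;\Z)$. Represent it by a closed one-form $\eta$ on $Y_B$. Since $\iota$ is an immersion, it lifts to a continuous map $S\to Y_B$. In the $\Z$-cover defined by $[\eta]$, this map has lifts $S_j$, $j\in\Z$, which the interior trajectories cross in increasing order. By compactness, a primitive of $\eta$ differs from $j$ by a uniformly bounded amount on $S_j$. Hence there is a constant $C$ such that
\[\int_0^T\eta(R)(\phi^t(x))\,dt\ge \frac{T}{T_0}-C\]
for all $T>0$ and all interior points $x$. By continuity this holds on all of $Y_B$.

For large $T$, the closed form $\frac1T\int_0^T(\phi^t)^*\eta\,dt$ is therefore positive on $R$, and it is cohomologous to $\eta$. Divide it by a positive integer so that its class is primitive, and integrate it to obtain $\theta$. Since $R$ is tangent to $\partial Y_B$, the map $\theta$ is a submersion on $Y_B$ and on $\partial Y_B$.
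\end{proof}

Now let $P\supset B$ have at least three elements. The composition $Y_P\to Y_B\to\R/\Z$ is again a fibration transverse to the flow. Its fibre $\Sigma=\Sigma_P$ is the fibre of $\theta$ blown up at finitely many points. It is connected and has at least three boundary components, so its Euler characteristic is negative. The first return map $f=f_P$ is a diffeomorphism of $\Sigma$. The form $d\lambda$ is an area form on the interior of $\Sigma$, and
\begin{equation}\label{eq: exact}
f^*\lambda-\lambda=d\tau,
\end{equation}
where $\tau$ is the return time. We set $\tau_+=\max\tau$.

Let $\Gamma=\pi_1(Y_P)$, and let $\deg:\Gamma\to\Z$ be the homomorphism induced by the fibration. Its kernel is $\pi_1(\Sigma)$. The space of trajectories in the universal cover of $Y_P$ is the universal cover $\widetilde\Sigma$ of $\Sigma$. So $\Gamma$ acts on $\widetilde\Sigma$, and we write $f_w$ for the action of $w$. The elements of degree $n$ correspond bijectively to the lifts of $f^{-n}$. If $\deg w>0$, then a fixed point of $f_w$ gives a closed trajectory, possibly iterated, that is freely homotopic to $w$. Its period is at most $\tau_+\deg w$.

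Fix a hyperbolic metric with geodesic boundary on $\Sigma$. The union of $\widetilde\Sigma$ and its limit set $\Lambda$ is a closed disk $D$ with boundary $\partial\widetilde\Sigma\cup\Lambda$. Each $f_w$ extends to an orientation preserving homeomorphism of $D$.

\subsection{The Nielsen--Thurston normal form}\label{sub: NT}

We refer to \cite{BLM, FM, FLP} for the following facts. The map $f$ is isotopic to a homeomorphism $g$ that permutes a finite, possibly empty, family of disjoint closed \emph{reducing annuli}. Their cores are essential, non-peripheral and pairwise non-parallel. The closures of the complementary components are called \emph{pieces}, and the first return map of $g$ on each piece is periodic or pseudo-Anosov. We choose the family minimal. Then the following holds.

\begin{itemize}
\item[($*$)] If a reducing annulus has periodic pieces on both sides, and $g^q$ ($q\geq 1$) is the identity on these pieces, then $g^q$ is a non-zero power of the Dehn twist on the annulus.
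\end{itemize}

The first return map of a reducing annulus may exchange its two boundary circles. In this case we isotope $g$ so that the first return map preserves a middle sub-annulus and acts on it by the involution $(x,y)\mapsto(-x,-y)$. We count this sub-annulus and its images as periodic pieces. The mapping torus of each orbit of the remaining annuli is then a thickened torus.

The isotopy identifies $Y_P$ with the mapping torus of $g$. This gives a second action $w\mapsto g_w$ of $\Gamma$ on $D$, and $g_w=f_w$ on $\Lambda$. We will use the homotopy invariance of the index of a fixed point class \cite{Jiang} in the following form: if $g_w$ has exactly one fixed point in $\widetilde\Sigma$, and its index is non-zero, then $f_w$ has a fixed point in $\widetilde\Sigma$.

The mapping torus of an orbit of periodic pieces is Seifert fibred by the trajectories of the suspension of $g$. The fibres are coherently oriented, the base is an oriented orbifold, and the singular fibres lie in the interior.

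\subsection{Three-manifolds and two special kinds of Reeb flows}\label{sub: topology}

We list the remaining facts that we need. The first two depend on the geometrization theorem; see \cite{AFW}.

\begin{itemize}
\item[(F1)] The group $\pi_1(Y)$ is residually finite.
\item[(F2)] Each prime summand of $Y$ is $\Sp^1\times\Sp^2$, aspherical, or a spherical space form. Their fundamental groups are the freely indecomposable free factors of $\pi_1(Y)$, which are unique up to order and isomorphism. The group of a spherical space form has at most one involution. If it is cyclic and non-trivial, the space form is a lens space.
\item[(F3)] The fundamental group of a closed oriented two-orbifold either has a closed orientable surface group of genus $\ge1$ as a subgroup of finite index, or is a finite subgroup of $SO(3)$. If it is cyclic and non-trivial, then the orbifold is a sphere with exactly two cone points, and the loop around either one generates the group \cite{Scott}.
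\item[(F4)] There are at least two simple orbits \cite{CGH}. If there are exactly two, then $Y$ is $\Sp^3$ or a lens space, and they are the cores of a genus one Heegaard splitting \cite{CGHL1}. In particular each of them generates $\pi_1(Y)$.
\item[(F5)] If $\lambda$ is Besse, its orbits have a common period \cite{Wadsley}. So they are the fibres of a Seifert fibration over a closed oriented orbifold.
\end{itemize}

\section{Proof of the main theorem}

We call a subgroup $H$ of $\pi_1(Y)$ \emph{rich} if the following two statements hold for every homomorphism $\rho$ from $\pi_1(Y)$ to a finite group $G$.
\begin{itemize}
\item[(R1)] If $\rho(H)$ is non-trivial, the set of simple orbits $\gamma$ with $\rho(\gamma)\neq1$ grows at least quadratically.
\item[(R2)] If $G$ is cyclic and $c\in\rho(H)$, the set of simple orbits $\gamma$ with $\rho(\gamma)=c$ grows at least quadratically.
\end{itemize}
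Subgroups and conjugates of rich groups are rich. A subgroup of $\Gamma$ is rich if its image in $\pi_1(Y)$ is rich, and a connected submanifold of $Y$ is rich if the image of its fundamental group is rich. All our results follow from the next theorem.

\begin{theorem}\label{thm: blocks}
Suppose that $\lambda$ has at least three simple orbits and is not Besse. Then every finite set of simple orbits is contained in a finite set $P$ of simple orbits with the following property. One can cut $Y$ along finitely many disjoint tori, which avoid $P$, into connected blocks of two kinds, \emph{rich blocks} and \emph{Seifert blocks}, so that:
\begin{itemize}
\item[i)] the tori and the rich blocks are rich;
\item[ii)] each Seifert block has non-empty boundary and is Seifert fibred, with coherently oriented fibres, over an oriented orbifold;
\item[iii)] if $\gamma\in P$ lies in a Seifert block, then $\gamma$ is a fibre, and the flow on $\partial_\gamma$ has a closed trajectory in the class of the regular fibre;
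\item[iv)] each singular fibre that is not in $P$ is freely homotopic to an iterate of a simple orbit that is not in $P$.
\end{itemize}
\end{theorem}

The idea is as follows. We puncture the section at the orbits that we want to count, and take the blocks from the normal form of the return map. Pseudo-Anosov pieces and Dehn twists produce many orbits, spread over the homotopy classes that they carry. If there are few non-contractible orbits, all these classes must be trivial. Then $\pi_1(Y)$ is a free product of orbifold groups, and the non-contractible orbits are cone points, which can be counted.

In the next three lemmas, $P\supset B$ is a finite set with at least three elements, and we use the notation of Sections \ref{sub: sections} and \ref{sub: NT}.

We start with twists. As in Le Calvez--Sambarino \cite{LS} and Le Calvez \cite{LC22}, we work in an annular cover. Let $a\in\pi_1(\Sigma)$ be represented by an essential simple closed curve, possibly a boundary component, and let $a^\pm\in\Lambda$ be its two fixed points. The centralizer $Z$ of $a$ in $\Gamma$ consists of the elements that fix both $a^+$ and $a^-$, and $Z\cap\pi_1(\Sigma)=\langle a\rangle$. Suppose that $Z$ contains an element of non-zero degree. Then $Z\cong\Z^2$.

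Let $J_0,J_1$ be the two components of $\partial D\setminus\{a^\pm\}$. The group $Z$ preserves each $J_i$, and $a$ acts freely on it. So the translation number on $J_i$ defines a homomorphism
\[r_i:Z\to\R,\qquad r_i(a)=1.\]

\begin{lemma}\label{lem: twist}
If $r_0\neq r_1$, then $Z$ is rich.
\end{lemma}

\begin{proof}
Since $r_1-r_0$ vanishes on $a$, we have $r_1-r_0=\delta\deg$, and we may assume $\delta>0$. Consider the non-empty open convex cone
\[\mathcal C=\{w\in Z\otimes\R:\ r_0(w)<0<r_0(w)+r_1(w)\}.\]
On $\mathcal C$ we have $r_1>0$ and $\deg>0$, and the set $\Omega=\mathcal C\cap\{\deg<1\}$ is bounded.

Let $w\in Z\cap\mathcal C$. We first show that $f_w$ has an interior fixed point. The quotient $\mathbb A=(D\setminus\{a^\pm\})/\langle a\rangle$ is a closed annulus whose interior covers the interior of $\Sigma$. The map $f_w$ descends to a homeomorphism $\varphi$ of $\mathbb A$ that is isotopic to the identity. Suppose that an essential simple closed curve $C$ in the interior is disjoint from $\varphi(C)$. We may assume that $C$ is smooth. Then $C$ and $\varphi(C)$ bound a compact annulus, on which the integral of $d\lambda$ is non-zero. By Stokes' formula this integral equals $\pm\int_C(\varphi^*\lambda-\lambda)$, which vanishes by \eqref{eq: exact}. So there is no such curve, and Theorem \ref{thm: PB} gives the fixed point. We obtain a closed trajectory $\gamma_w$ in $Y\setminus P$, in the class of $w$ and of period at most $\tau_+\deg w$.

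Next, let $w,w'\in Z\cap\mathcal C$ and $v\in\Gamma$ satisfy $vwv^{-1}=w'$. We claim that $v\in Z$. The translation numbers of $w$ and $w'$ are non-zero, so the only fixed points of $f_w$ and of $f_{w'}$ on $\partial D$ are $a^\pm$. Hence $f_v$ preserves $\{a^+,a^-\}$. If it exchanged these points, it would exchange $J_0$ and $J_1$, and $vav^{-1}$ would equal $a^{-1}$. This would give $r_1(w')=-r_0(w)$ and $r_0(w')=-r_1(w)$, which is impossible because $r_0+r_1>0$ on $\mathcal C$. The claim follows.

By the claim, distinct elements of $Z\cap\mathcal C$ are not conjugate in $\Gamma$. Moreover, every root in $\Gamma$ of such an element lies in $Z$. So, as $w$ runs over the primitive vectors of $Z$ in $\mathcal C$, the $\gamma_w$ are distinct simple orbits.

Finally, let $\rho$ be a homomorphism to a group $G$ of order $N$, and let $w_0\in Z$ be primitive. If $w\equiv w_0\pmod N$, then $\rho(w)=\rho(w_0)$. By Lemma \ref{lem: count}, the set of simple orbits whose image is conjugate to $\rho(w_0)$ grows at least quadratically. If $\rho(Z)$ is non-trivial, some basis vector has non-trivial image, and (R1) follows. If $G$ is cyclic, then $Z$ has a basis $e_1,e_2$ with $e_2\in\ker\rho$. Every element of $\rho(Z)$ is then the image of a primitive vector $je_1+e_2$, and (R2) follows.
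\end{proof}

The next lemma combines two known ideas: the Chebotarev property of hyperbolic flows \cite{McMullen, PP}, and the persistence of pseudo-Anosov orbits under isotopy \cite{AF, Boyland}.

\begin{lemma}\label{lem: pA}
The mapping torus $N$ of an orbit of pseudo-Anosov pieces is rich.
\end{lemma}

\begin{proof}
Let $\rho$ be a homomorphism to a finite group, and let $c\in\rho(\pi_1(N))$. It suffices to find exponentially many simple Reeb orbits whose image is conjugate to $c$. We first do this for the suspension of $g$.

Let $E$ be one of the pieces and $g_0$ its first return map, with dilatation $\kappa>1$. Choose a Markov partition for $g_0$ \cite{FLP}. The interiors of the rectangles are disks without singular points. So the transition graph maps to $N$, and $\rho$ assigns a holonomy to each directed loop based at a fixed rectangle $Q$.

Every element $x\in\rho(\pi_1(N))$ is the holonomy of such a loop $p_x$. Indeed, consider the connected cover of $N$ defined by $\ker\rho$. The lifted flow is the suspension of a pseudo-Anosov map of a connected surface, so it is transitive. Hence some trajectory goes from a lift of $Q$ to its translate by $x$, and after a small perturbation it meets only the interiors of the rectangles.

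Up to constant factors, there are $\kappa^n$ based loops of length $\le n$. By appending a suitable $p_x$ to each of them, we see that the same is true of the loops with holonomy $c$. Only $O(n\kappa^{n/2})$ loops of length $\le n$ are proper powers. With finitely many exceptions, distinct primitive cycles correspond to distinct periodic orbits that avoid the boundaries of the rectangles, and each cycle is freely homotopic to its orbit. So, for large $n$, the map $g_0$ has at least $C\kappa^n/n$ regular interior periodic orbits of period $\le n$ with image conjugate to $c$, where $C>0$.

Let $w\in\Gamma$ represent one of these orbits. Then $g_w$ fixes a point $z$ in a lift $\widetilde E$ of $E$. The two transverse measures define pseudo-distances $d^s,d^u$ on $\widetilde E$. The map $g_w$ multiplies each of them by a constant different from $1$, and $d^s+d^u$ separates $z$ from every other point and from every boundary line of $\widetilde E$. Hence $g_w$ fixes no other point of $\widetilde E$ and preserves no boundary line of $\widetilde E$. Every point outside $\widetilde E$ lies behind exactly one of these lines. So $z$ is the only fixed point of $g_w$ in $\widetilde\Sigma$, and $w$ preserves no component of $\partial\widetilde\Sigma$.

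The index of $z$ is $\pm1$. Therefore $f_w$ has a fixed point in $\widetilde\Sigma$, which must be interior. We get a closed Reeb trajectory in the class of $w$, of period at most $\tau_+\deg w$. A root of $w$ commutes with $w$, so it fixes $z$; as $w$ represents a simple trajectory of the suspension of $g$, it is not a proper power. The uniqueness of $z$ also shows that different orbits of $g$ give non-conjugate elements. So these Reeb orbits are simple and distinct.
\end{proof}

\begin{lemma}\label{lem: singular}
Every singular fibre of the mapping torus of an orbit of periodic pieces is freely homotopic to a closed Reeb trajectory in $Y\setminus P$.
\end{lemma}

\begin{proof}
Let $w$ represent the singular fibre. Then $g_w$ preserves a lift $\widetilde E$ of a periodic piece and has finite order $\ge2$ on it. It preserves no boundary line of $\widetilde E$, since otherwise it would fix that line pointwise and be the identity on $\widetilde E$.

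Orient the boundary lines of $\widetilde E$ as its boundary. Distinct lines have distinct terminal points in $\Lambda$, also when the piece is an annulus. Each terminal point is therefore periodic but not fixed under $g_w$, and hence under $f_w$. So the orientation preserving circle homeomorphism $f_w|_{\partial D}$ has no fixed point. By Brouwer's theorem, $f_w$ has a fixed point in the interior of $D$.
\end{proof}

\begin{lemma}\label{lem: infinite order}
Suppose that $\lambda$ has at least three simple orbits and is not Besse. Then there is a finite set $P_0\supset B$ with at least three elements such that, for every finite $P\supset P_0$, the isotopy class of $f_P$ has infinite order.
\end{lemma}

\begin{proof}
Fix $P_1\supset B$ with at least three elements. For $P\supset P_1$, an isotopy from a power of $f_P$ to the identity descends to $\Sigma_{P_1}$. So if the class of $f_{P_1}$ has infinite order, we take $P_0=P_1$.

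Otherwise some power $\varphi=f_{P_1}^q$ is the endpoint of an isotopy $I$ from the identity. We have $\varphi\ne\mathrm{Id}$ because $\lambda$ is not Besse. Collapse each boundary circle of $\Sigma=\Sigma_{P_1}$ to a point. This gives a homeomorphism of a closed surface, which has at least three fixed points and preserves the measure $d\lambda$. We check that it is Hamiltonian. Every class in the first cohomology of the closed surface is represented by a closed form $\alpha$ on $\Sigma$ that vanishes near $\partial\Sigma$. The function $u(x)=\int_{I(x)}\alpha$ vanishes near $\partial\Sigma$ and satisfies $du=\varphi^*\alpha-\alpha$. By Stokes' formula and \eqref{eq: exact},
\[\int_\Sigma u\,d\lambda=\int_\Sigma\alpha\wedge\lambda-\int_\Sigma\varphi^*\alpha\wedge\lambda=\int_\Sigma\varphi^*\alpha\wedge(\varphi^*\lambda-\lambda)=0.\]

By Theorem \ref{thm: LC}, $\varphi$ has an interior periodic point that is not fixed. Add its Reeb orbit to $P_1$ to obtain $P_0$. Let $P\supset P_0$, and suppose that the class of $f_P$ has finite order. Then $f_P^q$ is isotopic to a periodic homeomorphism, which is not the identity because it moves a boundary circle. Collapsing the circles that come from $P\setminus P_1$, we get a non-trivial periodic homeomorphism of $\Sigma_{P_1}$ that is isotopic to the identity. This is impossible on a surface of negative Euler characteristic.
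\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: blocks}]
Let $P$ be the union of the given set and $P_0$, and let $g$ be the normal form of $f_P$. Cut $Y_P$ along the middle torus of each of the thickened tori of Section \ref{sub: NT}. Up to collars, each resulting part is the mapping torus of an orbit of pieces. The pseudo-Anosov parts are rich by Lemma \ref{lem: pA}, and the periodic parts are Seifert fibred. By Lemma \ref{lem: infinite order}, $g$ is not periodic, so each periodic part is adjacent to a cutting torus.

We show that every cutting torus is rich. It comes from a reducing annulus $A$. If $A$ is adjacent to a pseudo-Anosov piece, the torus is homotopic into a rich part. Otherwise $A$ has periodic pieces of negative Euler characteristic on both sides. Choose a lift of $A$, let $a$ generate its stabilizer in $\pi_1(\Sigma)$, and let $\widetilde E_0,\widetilde E_1$ be the adjacent lifted pieces. We number them so that $\widetilde E_i$ has limit points in $J_i$. Take $q$ as in ($*$), and let $h_i$ be the element of degree $q$ for which $g_{h_i}$ is the identity on $\widetilde E_i$. Then $h_i$ commutes with $a$, and it fixes points of $J_i$, so $r_i(h_i)=0$. By ($*$), $h_1=a^th_0$ with $t\neq0$. Hence
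\[r_1(h_0)=-t\ne0=r_0(h_0).\]
By Lemma \ref{lem: twist}, the centralizer of $a$ is rich. It contains the group of the torus.

It remains to glue in the solid tori $V_\gamma$, $\gamma\in P$. If $\partial_\gamma$ lies in a pseudo-Anosov part, we add $V_\gamma$ to this part. This does not change the image of its group in $\pi_1(Y)$.

Suppose that $\partial_\gamma$ lies in a periodic part. Let $J_0$ be a boundary line of $\widetilde\Sigma$ with stabilizer $\pi_1(\partial_\gamma)$, let $a$ generate its stabilizer in $\pi_1(\Sigma)$, and let $h\in\pi_1(\partial_\gamma)$ be the class of the regular fibre. As above, $r_1(h)=0$. There are two cases.
\begin{itemize}
\item If $r_0(h)\ne0$, then $\partial_\gamma$ is rich by Lemma \ref{lem: twist}, and so is $V_\gamma$. We add $\partial_\gamma$ to the cutting tori and take $V_\gamma$ as a rich block.
\item If $r_0(h)=0$, then $f_h$ has a fixed point on $J_0$. So the flow on $\partial_\gamma$ has a closed trajectory in the class $h$. This trajectory projects to a positive iterate of $\gamma$, so $h$ is not a meridian of $V_\gamma$. The Seifert fibration therefore extends over $V_\gamma$ with $\gamma$ as a fibre, and we add $V_\gamma$ to the periodic part.
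\end{itemize}
We take the enlarged pseudo-Anosov parts as rich blocks and the enlarged periodic parts as Seifert blocks. This gives i), ii) and iii), and iv) follows from Lemma \ref{lem: singular}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $\mathcal S$ be the set of non-contractible simple orbits, and suppose that i) fails. If there are only two simple orbits, ii) follows from (F4). So we assume that there are at least three.

Suppose first that $\lambda$ is not Besse. Let $\mathcal S_0\subset\mathcal S$ be finite, and apply Theorem \ref{thm: blocks} with $P\supset\mathcal S_0$. By (F1) and (R1), every rich subgroup of $\pi_1(Y)$ is trivial. So all loops in the tori and in the rich blocks are contractible. So are all regular fibres, because the Seifert blocks have boundary.

By van Kampen's theorem, $\pi_1(Y)$ is the fundamental group of a graph of groups, with a vertex for each block and an edge for each torus. Killing the loops just listed does not change the group. It makes the edge groups and the groups of the rich blocks trivial. It turns the group of a Seifert block into that of the closed orbifold $O_i$ obtained from the base by capping the boundary with disks. Hence
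\begin{equation}\label{eq: free product}
\pi_1(Y)\cong F_m*\pi_1^{\mathrm{orb}}(O_1)*\cdots*\pi_1^{\mathrm{orb}}(O_s),
\end{equation}
where the free group $F_m$ is the fundamental group of the graph. Up to conjugacy, a singular fibre generates the same cyclic subgroup as the loop around its cone point.

If $\lambda$ is Besse, we use the fibration in (F5). Its regular fibres are contractible, since there are infinitely many of them with the same period. So \eqref{eq: free product} holds with $m=0$ and $s=1$.

In both cases, each non-trivial group $\pi_1^{\mathrm{orb}}(O_i)$ is freely indecomposable and is not $\Z$. By (F2), it is the fundamental group of an aspherical or spherical prime summand of $Y$. In the aspherical case, all its subgroups of finite index would have non-zero third homology, which contradicts (F3). So it is a finite subgroup of $SO(3)$ with at most one involution, and hence it is cyclic. Therefore $Y$ is a connected sum of $m$ copies of $\Sp^1\times\Sp^2$ and $\ell$ lens spaces, where $\ell$ is the number of non-trivial orbifold groups in \eqref{eq: free product}. By (F3), exactly $2\ell$ fibres are non-contractible.

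In the Besse case the fibres are the simple orbits, and we are done. In the other case, each orbit of $\mathcal S_0$ lies in a Seifert block and is one of these $2\ell$ fibres. Since $\ell$ depends only on $Y$, the set $\mathcal S$ is finite, and we may take $\mathcal S_0=\mathcal S$. If one of the $2\ell$ fibres were not in $P$, then Theorem \ref{thm: blocks} iv) would give a non-contractible simple orbit outside $P$. This is impossible, so $\sharp\mathcal S=2\ell$.

We turn to the converse. Write an oriented lens space as the quotient of $\Sp^3\subset\mathbb C^2$ by $(z_1,z_2)\mapsto(\zeta z_1,\zeta^bz_2)$, where $\zeta=e^{2\pi i/p}$ and $1\le b<p$ is prime to $p$. The flow
\[(z_1,z_2)\mapsto(e^{it}z_1,e^{i(b+1)t}z_2)\]
is the Reeb flow of an ellipsoid, and it descends to the quotient. Suppose that $(\zeta^j,\zeta^{jb})$ preserves an orbit on which $z_1z_2\ne0$. Then $e^{it}=\zeta^j$ and $e^{i(b+1)t}=\zeta^{jb}$ for some $t$, so $\zeta^j=1$. Thus all simple orbits in the lens space are contractible, except the two coordinate circles, which generate the fundamental group.

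Take the disjoint union of $\ell$ such lens spaces and of $\Sp^3$ with the Hopf flow. Choose disjoint invariant solid tori around contractible orbits, away from the $2\ell$ exceptional orbits: one in each lens space and $\ell+2m$ in $\Sp^3$. Pair the solid torus of each lens space with one in $\Sp^3$, and pair the remaining $2m$ among themselves. For each pair $V,V'$, form the contact connected sum at interior points of $V$ and $V'$, leaving the contact form unchanged outside small balls (see \cite{Geiges}). This gives a contact form on the required manifold.

Each region $V\# V'$ is invariant, because the flow is unchanged near its boundary. Its fundamental group is generated by two loops that are contractible in $Y$. So all periodic orbits in these regions are contractible. The orbits outside them are unchanged, and exactly $2\ell$ of those are non-contractible.
\end{proof}

\section{Symmetric orbits and non-contractible closed geodesics on Finsler \texorpdfstring{$\R P^2$}{RP2}}

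We begin with what is known about the projective plane. A closed geodesic is \emph{prime} if it is not an iterate. We count closed geodesics as oriented curves, up to a shift of the parameter. Katok's metrics \cite{Katok} descend to $\R P^2$, where they have exactly two prime closed geodesics, both non-contractible. So the first case of Theorem \ref{thm: finsler} occurs.

For bumpy metrics, Taimanov \cite{Taimanov} found two non-contractible closed geodesics on $\R P^2$. This was extended to $\R P^n$ by Liu and Xiao \cite{LX}, and to all closed manifolds with fundamental group $\Z/2\Z$ by Duan, Liu and Wang \cite{DLW}. The dichotomy of Theorem \ref{thm: finsler} was proved in \cite{LWY2} when the flag curvature satisfies $(r/(1+r))^2<K\le1$, where $r$ is the reversibility. The dichotomy for Finsler two-spheres \cite{CGHL2} does not imply it, because the geodesics that it provides need not be invariant under the antipodal map.

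Our approach is to lift the blocks of Theorem \ref{thm: blocks} to a cyclic cover. If there are few symmetric orbits, the symmetry moves every rich set. The symmetric orbits are then fibres of invariant Seifert blocks, and we count them by applying the Lefschetz formula twice.

\begin{lemma}\label{lem: lefschetz}
Let $\lambda$, $\chi$, $\widehat Y$ and $c$ be as in Theorem \ref{thm: residue}, and let $\sigma$ be the deck transformation of $\widehat Y$ given by $c$. Suppose that the set of simple orbits with $\chi(\gamma)=c$ does not grow at least quadratically. Then the lifted flow has at most $2b_1(\widehat Y)+2$ simple orbits invariant under $\sigma$. If $b_1(\widehat Y)=0$, it has exactly two.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the set of simple orbits $\gamma$ in $Y$ with $c\in\langle\chi(\gamma)\rangle$. The $\sigma$-invariant simple orbits are the components of the preimages of the orbits of $\mathcal S$. If $\lambda$ has only two simple orbits, the lemma follows from (F4). Otherwise, let $\mathcal S_0\subset\mathcal S$ be finite, apply Theorem \ref{thm: blocks} with $P\supset\mathcal S_0$, and lift the tori, the blocks and the fibrations to $\widehat Y$.

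By (R2), $c$ does not lie in the image under $\chi$ of any rich group. So $\sigma$ preserves no lift of a torus, of a rich block, or of a regular fibre. In particular, the lifts of the orbits of $\mathcal S_0$ are $\sigma$-invariant fibres of Seifert blocks. We count all such fibres.

Let $\mathcal G$ be the connected graph with a vertex for each lifted block and an edge for each lifted torus. The map $\sigma$ acts on $\mathcal G$ and preserves no edge. By the Lefschetz formula, the number of invariant blocks is
\begin{equation}\label{eq: blocks}
n=1-\mathrm{tr}\big(\sigma|H_1(\mathcal G;\R)\big)\le1+b_1(\mathcal G).
\end{equation}
For $1\le i\le n$, let $S_i$ be the closed oriented surface obtained by capping the base of the $i$-th invariant block, and let $g_i$ be its genus. The map $\sigma$ induces an orientation preserving homeomorphism of $S_i$ of finite order. It moves every capping disk, so it is not the identity. Its fixed points correspond to the invariant fibres of the block, and each has index one. Their number is therefore $2-\mathrm{tr}(\sigma|H_1(S_i;\R))\le2+2g_i$.

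As in \eqref{eq: free product}, $\pi_1(\widehat Y)$ surjects onto $\pi_1(\mathcal G)*\pi_1(S_1)*\cdots*\pi_1(S_n)$. So $b_1(\mathcal G)+2\sum_ig_i\le b_1(\widehat Y)$. The total number $\nu$ of invariant fibres thus satisfies
\[\nu\le2n+2\sum_{i=1}^ng_i\le 2b_1(\widehat Y)+2.\]
If $b_1(\widehat Y)=0$, then $n=1$, $g_1=0$ and $\nu=2$.

The bound does not depend on $\mathcal S_0$. So $\mathcal S$ is finite, and we may take $\mathcal S_0=\mathcal S$. An invariant fibre projects to a singular fibre $\beta$ with $c\in\langle\chi(\beta)\rangle$. If $\beta$ were not in $P$, Theorem \ref{thm: blocks} iv) would give an orbit of $\mathcal S$ outside $P$. Hence the invariant fibres are exactly the $\sigma$-invariant simple orbits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: residue}]
Every simple orbit with $\chi(\gamma)=c$ has a $\sigma$-invariant lift, and distinct orbits have distinct lifts. So the theorem follows from Lemma \ref{lem: lefschetz}.
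\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: symmetric}]
Suppose that $\lambda$ is Besse. Then $\sigma$ induces an orientation preserving homeomorphism of finite order on the base of the fibration, whose genus $g$ satisfies $2g\le b_1(Y)$. If this homeomorphism is the identity, there are infinitely many invariant orbits of bounded period. Otherwise it has at most $2+2g$ fixed points, and exactly two if $g=0$.

Suppose that $\lambda$ is not Besse. It descends to a contact form on $Y/\langle\sigma\rangle$, which is not Besse either. Let $\chi$ be the homomorphism that defines the cover $Y\to Y/\langle\sigma\rangle$, and let $c$ be the generator of $\Z/k\Z$ that corresponds to $\sigma$. A simple orbit of period $T$ with $\chi(\gamma)=c$ lifts to a $\sigma$-invariant simple orbit of period $kT$. So either the invariant orbits grow at least quadratically, or Lemma \ref{lem: lefschetz} applies to the quotient.
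\end{proof}

\begin{remark}\label{rem: sharp}
Take the contact form of Theorem \ref{thm: main} on the connected sum of $\ell\ge1$ copies of $\R P^3$. Lift it to the double cover that is non-trivial on each summand. This cover has $b_1=\ell-1$, and it carries exactly $2\ell=2b_1+2$ symmetric simple orbits. So the bounds in Theorems \ref{thm: symmetric} and \ref{thm: residue} are sharp.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm: finsler}]
Lift $F$ to $\Sp^2$. The geodesic flow on the unit tangent bundle $S_F\Sp^2\cong\R P^3$ is the Reeb flow of the Hilbert form, and periods are lengths. The differential $\sigma$ of the antipodal map is a free involution that preserves this form. The non-contractible prime closed geodesics of length $l$ on $\R P^2$ correspond bijectively to the $\sigma$-invariant simple orbits of period $2l$. Since $b_1(\R P^3)=0$, the result follows from Theorem \ref{thm: symmetric}.
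\end{proof}

\begin{remark}
If $F$ is reversible, the first case of Theorem \ref{thm: finsler} does not occur, in agreement with the conjecture in \cite{LWY2}. Indeed, suppose that it does. A shortest non-contractible closed geodesic is simple, and its two orientations give the two orbits $\gamma,\bar\gamma$ in $S_F\R P^2$. There are infinitely many simple orbits in all \cite{DMMS}. By \eqref{eq: blocks}, or by (F5), $\gamma$ and $\bar\gamma$ are fibres of a single Seifert fibration, whose regular fibre $h$ projects to a contractible loop in $\R P^2$.

Let $W$ be the complement of $\gamma\cup\bar\gamma$. Identify the geodesic with a projective line. The other oriented lines fibre $W$ over an open annulus, so $W\cong\mathbb T^2\times\R$, and $h$ is primitive in $H_1(W)\cong\Z^2$. The map $j(q,v)=(q,-v)$ reverses the flow and exchanges $\partial_\gamma$ and $\partial_{\bar\gamma}$. The simple closed trajectories on both tori have class $h$, so $j_*h=-h$. The class $e$ of a line also satisfies $j_*e=-e$, while $j_*$ fixes the non-zero class of a unit tangent circle. So $e$ is a multiple of $h$. This is a contradiction, because a line is not contractible in $\R P^2$.
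\end{remark}

\end{document}
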